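# The scaling limit of supercritical Liouville first passage percolation in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the exponential metric of a log-correlated Gaussian field on $\mathbb R^d$ has a scaling limit whenever its distance exponent is positive. This includes the critical and supercritical phases, where for $d\ge3$ even non-degenerate subsequential limits were not known to exist.

**Contents.** 1. Introduction. 2. Hubs. 3. Tightness. 4. Quasi-loops. 5. Comparing two meshes. 6. The limit process.

## 1. Introduction

Liouville first passage percolation is a model for a random metric. One smooths a log-correlated Gaussian field at scale $2^{-n}$ and uses its exponential to weigh the lengths of paths. We work with the version of Ding, Gwynne and Zhuang [DGZ]. Fix $d\ge2$, $\xi>0$ and a smooth, radial, compactly supported $\mathfrak K\ge0$ with $\int\mathfrak K^2=1$. For a white noise $W$ on $\mathbb R^d\times(0,\infty)$ put
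$$h_n(z)=\int_{2^{-n}}^1\!\int_{\mathbb R^d}\mathfrak K\Big(\frac{y-z}s\Big)s^{-(d+1)/2}\,W(dy,ds),\qquad \ell_n(P)=2^n\int_Pe^{\xi h_n(z)}|dz|.$$
Let $D_n(x,y;U)$ be the infimum of $\ell_n$ over paths from $x$ to $y$ in $U$, and omit $U$ when it is $\mathbb R^d$. The factor $2^n$ is absent in [DGZ] and only changes the normalization. The phases of the model are described by one exponent.

**Theorem** (Ding, Gwynne and Zhuang [DGZ, Proposition 1.1]). *There is a continuous non-increasing function $Q=Q(\xi)$ such that the median of $D_n(0,e_1;(-2,2)^d)$ is $2^{\xi Qn+o(n)}$.*

In the plane, with the heat kernel as the mollifier, the limit is the Liouville quantum gravity metric. For $Q>2$ tightness is due to Ding, Dubédat, Dunlap and Falconet [DDDF], and uniqueness to Gwynne and Miller [GM]. The range $0<Q\le2$ was settled by Ding and Gwynne [DG1, DG2]. All these proofs use the fact that planar paths can be forced to cross.

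For $d\ge3$, [DGZ] proves tightness in the subcritical phase $Q>\sqrt{2d}$, and Contreras Hip and Zhuang [CZ] develop the properties of the subsequential limits there. Both papers rely on the uniform continuity of these metrics. When $Q<\sqrt{2d}$ uniform continuity fails, because thick points of the field move to infinite distance. Constructing the metric in this phase is posed as an open problem in [DGZ, Remark 1.3 and the final section], as is uniqueness of the limit. We prove the following.

**Theorem 1.** *Let $d\ge2$ and $Q(\xi)>0$, and let $\lambda_n$ be the median of $D_n(0,e_1)$. Then $D_n/\lambda_n$ converges in probability, in the topology of lower semicontinuous functions, to a random metric $D_\infty:\mathbb R^d\times\mathbb R^d\to[0,\infty]$. For fixed $x\ne y$, $D_n(x,y)/\lambda_n$ converges in probability to $D_\infty(x,y)$, which is almost surely positive and finite.*

Here $f_n\to f$ means that $\liminf f_n(a_n)\ge f(a)$ whenever $a_n\to a$, and that $f_n(a_n)\to f(a)$ for some such sequence. This metrizable topology [B] is the one used in [DG1]. The theorem makes no distinction between the phases, but its purpose is the range $0<Q\le\sqrt{2d}$.

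### 1.1. Sketch of the proof

In comparing two meshes directly we follow Kozma [K], who constructed the scaling limit of loop-erased random walk in three dimensions, where planar topology is equally unavailable. His argument has three steps, which have analogues in ours.

1. A general path in space need not be hittable, but the path of interest is.
2. Hence that path has no quasi-loops, so a single small block has little influence on it.
3. Two meshes can then be compared directly by changing one block at a time. Averaging over the choice of block replaces a worst case estimate by a first moment.

For us, hitting a path means reaching it at small cost, and a general path may be surrounded by thick points. A cheap path, however, spreads its length over many scales and places, and this forces it to contain points that can be reached (Lemma 2.2). So it can be rerouted around a block. Averaging over the position of the block relative to the coarse field gives a variance bound, and with it tightness (Section 3). A Wiener shell test then excludes quasi-loops (Section 4).

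Finally, let $D,D'$ be the normalized metrics for two meshes, and let $C_*$ be the best asymptotic constant in $D'\le C_*D$. Suppose their ratio is not constant. We change the field in one block on a geodesic, so that the new geodesic passes a place where the ratio is less than $C_*$. This hardly affects the total distances and changes probabilities by a bounded factor. Summing over the blocks shows that such places carried a fixed fraction of the length to begin with, so $C_*$ was not the best constant (Section 5).

Readers who know [DGZ] will probably want Lemma 2.2 and Section 3. Readers who know [GM] may read the statements in Section 4 and go to Section 5.2.

### 1.2. About the settings

Unlike [K], we do not glue lattices, and we obtain no rate of convergence. We say nothing about $Q\le0$, where a further phase is suggested in [DGZ2]. The tightness theorem of [DGZ] is not used.

Several ingredients are borrowed. Chaining through percolation clusters at all scales appears in [DGZ]. Bootstrapping a ratio of quantiles through a variance bound comes from [DDDF, DG1]. Optimal Lipschitz constants, and bump functions that steer a geodesic, come from [GM, DG2]; our first moment replaces the longer probabilistic arguments there. The choice of scales in Section 5.1 is modeled on [DG3]. The iteration in Lemma 4.2 is a standard device of elliptic regularity [GG].

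### 1.3. Preliminaries

We write $|\cdot|$ for the supremum norm, $B(x,r)$ for the closed cube, and $\mathbb L_m=2^{-m}\mathbb Z^d$. Points of $\bigcup_m\mathbb L_m$ are *dyadic*. Paths are rectifiable. Let $\mathfrak K$ be supported in $B(0,b)$. Constants $C,c$ depend on $d,\xi,\mathfrak K$ and may change from line to line.

The $m$-th *layer* is the noise with $s\in(2^{-m},2^{1-m}]$. Put $h_0=0$, $g_m=h_m-h_{m-1}$ and $h_{k,n}=h_n-h_k$. The $g_m$ are smooth, stationary and independent. The value $g_m(z)$ depends only on layer $m$ above $B(z,b2^{1-m})$. The length $2^n\int_Pe^{\xi h_{k,n}}|dz|$ has the law of $\ell_{n-k}(2^kP)$, jointly in $P$.

Replacing $W$ by $W+\varphi$, for $\varphi\in L^2$, adds to $g_m$ a function $f_m$. By Cauchy–Schwarz,
$$|f_m(z)|\le\text{the }L^2\text{ norm of }\varphi\text{ on layer }m\text{ above }B(z,b2^{1-m}).\tag{1.1}$$
We use Gaussian concentration, the Gaussian Poincaré inequality and the Cameron–Martin formula in their standard forms [Bo].

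Let $q=q(\xi)$ be the supremum of the $s$ with the following property. For every $R$, with probability tending to 1, all paths in $B(0,R)$ of diameter at least $1/R$ have $\ell_n\ge2^{sn}$. Since $\sup_{B(0,R)}|h_n|\le Cn$ with probability tending to 1, $q$ is Lipschitz in $\xi$. Also $q(0)=1$.

## 2. Hubs

### 2.1. Background on percolation

Declare each site of $\mathbb Z^d$ open or closed, and let clusters be $*$-connected. An *$s$-hub* is a site that neither belongs to, nor is separated from infinity by, a closed cluster of diameter less than $s$. Let $\gamma$ be a nearest neighbor path, and suppose all closed clusters within distance $s+1$ of it have diameter less than $s$. Then:

- **(P1)** If $\operatorname{diam}\gamma\ge s$, then $\gamma$ contains an $s$-hub, and this hub is open.
- **(P2)** If the ends of $\gamma$ are $s$-hubs, they are joined by an open $*$-path within distance $s+1$ of $\gamma$.

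Indeed, fill the holes of the small closed clusters. Distinct maximal filled clusters are not adjacent, which gives (P1). The outer $*$-boundary of each is open and connected [DP, Lemma 2.1], so $\gamma$ can go around it, which gives (P2).

### 2.2. Definition

Put $N_0=\lceil3\sqrt d\rceil+2$, $R_0=(4N_0+7)\sqrt d$ and
$$X_n=D_n(B(0,1),\partial B(0,2)),\qquad Y_n=\max_{y\in\mathbb L_1\cap B(0,1)}D_n(0,y;B(0,R_0)).$$
Consider site percolations in which sets at distance more than $2(R_0+b)$ are independent and sites are closed with probability at most $4\delta$. By the Peierls argument we can fix $\delta\in(0,\frac1{10})$ so that a given site lies in a closed cluster of diameter at least $s\geq 1$ with probability at most $e^{-s}$.

Let $a_n$ satisfy $\mathbb P(X_n<a_n)\le\delta\le\mathbb P(X_n\le a_n)$. For $\rho\ge\sqrt d$ consider the statement
$$\mathbb P(Y_n>\rho a_n)\le\delta.\tag{H$_n$}$$
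**Throughout this section we fix $n$ and assume (H$_{n'}$) for all $n'<n$.** No constant depends on $n$ or $\rho$.

For $1\le m\le n$, a site $p\in\mathbb L_m$ is *open* if the copies of $X_{n-m}$ and $Y_{n-m}$, built from $h_{m,n}$ around $p$, are at least $a_{n-m}$ and at most $\rho a_{n-m}$ respectively. Define the *weight*
$$w_m(z)=a_{n-m}e^{\xi h_m(z)}\qquad(0\le m\le n).$$
For $m>n$ all sites are open, and $w_m=2^{n-m}w_n$.

**Definition.** The pair $(y,k)$ is *$(R,t)$-regular* if the following hold in $B(y,R2^{-k})$.

- **(R1)** For $m\ge k+t$, no closed $*$-connected subset of $\mathbb L_m$ has diameter at least $(m-k)^22^{-m}$.
- **(R2)** For $m\ge1$, $|g_m|+2^{-m}|\nabla g_m|\le\max(t,|m-k|)^{2/3}$.

A union bound gives
$$\mathbb P\big((0,0)\text{ is not }(R,t)\text{-regular}\big)\le CR^de^{-ct^{4/3}}.\tag{2.1}$$
Given a regular pair and $m\ge k+t$, write $u=m-k$ and $r_m=u^32^{-m}$. Let $\pi_m(z)$ be the $u^2$-hub of $\mathbb L_m$ nearest to $z$, breaking ties lexicographically. Let $\pi_\infty(z)=z$.

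**Lemma 2.1.** *Let $t$ exceed a suitable constant, let $(y,k)$ be $(R,t)$-regular, and let $z,z'\in B(y,(R-1)2^{-k})$ and $m\ge k+t$. Then $|\pi_m(z)-z|\le r_m$, and:*

1. *$w_m(z')\le e^{u^{3/4}}w_m(z)$ if $|z-z'|\le20r_m$.*
2. *$D_n(z,\partial B(z,r_m))\ge e^{-u^{3/4}}w_m(z)$.*
3. *For $m<J\le\infty$,*
$$D_n(\pi_m(z),\pi_J(z);B(z,r_m))\le\rho\sum_{l=m}^Je^{(l-k)^{3/4}}w_l(z).$$
4. *With $[z,z']$ denoting the segment,*
$$D_n\big(\pi_m(z),\pi_m(z');[z,z']+B(0,r_m)\big)\le\rho e^{u^{3/4}}(1+2^m|z-z'|)\max_{[z,z']}w_m.$$

*Proof.* By (R2), the oscillation of $h_{m\wedge n}$ over distance $20r_m$ is at most
$$C\sum_{l\le m}\min(1,u^32^{l-m})(u+m-l)^{2/3}\le Cu^{2/3}\log u.$$
So this oscillation, and any power of $u$, can be absorbed in $e^{u^{3/4}}$. In particular (1) holds.

By (P1) there is a hub within $Cu^22^{-m}$ of $z$. Also by (P1), a path from $z$ to $\partial B(z,r_m/2)$ passes within $2^{-m}$ of an open site. It must then cross the shell around that site, which gives (2). Statement (4) follows from (P2) by adding the costs of the steps of the open path.

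For (3), use (P2) to find an open path in $\mathbb L_m$ from $\pi_m(z)$, of diameter between $3u^2$ and $Cu^2$ steps. Within $2^{-m}$ of its sites runs a nearest neighbor path of $\mathbb L_{m+1}$, which contains a hub by (P1). The definition of $Y$ joins this hub to a site of the open path, and (P2) joins it to $\pi_{m+1}(z)$. This bounds the distance from $\pi_m(z)$ to $\pi_{m+1}(z)$. Sum over the levels. ∎

### 2.3. Cheap paths are hittable

**Lemma 2.2.** *In the setting of Lemma 2.1, let $B(v,\beta)\subset B(y,(R-1)2^{-k})$. Let $P$ be a path meeting $\partial B(v,\alpha)$ and $\partial B(v,\beta)$, and assume $r_m\le(\beta-\alpha)/4$. Then the average, over $\tau$ in the middle half of $[\alpha,\beta]$, of $\max_{P\cap\partial B(v,\tau)}w_m$ is at most*
$$e^{2u^{3/4}}\,2^{-m}\,\frac{\ell_n(P)}{\beta-\alpha}.$$

In words, the weights decay geometrically at most points of a cheap path. By Lemma 2.1(3), such points are close to the hubs.

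*Proof.* If $z\in P\cap\partial B(v,\tau)$, then $P$ joins $z$ to $\partial B(z,r_m)$. By Lemma 2.1(2), $e^{-u^{3/4}}w_m(z)$ is at most the length of $P$ in $\{z':||z'-v|-\tau|\le r_m\}$. The average of that length is at most $4r_m\ell_n(P)/(\beta-\alpha)$. ∎

The *$m$-skeleton* of a path consists of its starting point $z_0$ and the successive points $z_1,\dots,z_I$ at which it has moved a further distance $10m^32^{-m}$. The arcs between them are its *pieces*.

**Lemma 2.3.** *For $\varepsilon\in(0,\delta/2)$ there is $m_0$ such that, for $m_0\le m\le n$, the following holds with probability at least $1-\varepsilon$. The pair $(0,0)$ is $(10,m)$-regular, and every path in $B(0,9)$ of diameter at least $\frac14$ satisfies*
$$\sum_{j<I}e^{\xi h_m(z_j)}\ge2^{(q-\varepsilon)m}.$$
*Moreover, $a_n\ge2^{(q-2\varepsilon)m}a_{n-m}$.*

*Proof.* On the regular event, the polygon through the skeleton has $\ell_m$-length at most $2^{o(m)}$ times the sum. Its diameter is at least $\frac15$, so the definition of $q$ gives the first claim. Applying Lemma 2.1(2) to each piece gives $X_n\ge2^{(q-2\varepsilon)m}a_{n-m}$ on the same event. This event meets $\{X_n\le a_n\}$. ∎

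## 3. Tightness

When $q>0$, put $\theta=\min(q,1)/10$. For large $m\le n$, Lemma 2.3 gives
$$a_{n-m}\le2^{-5\theta m}a_n,\tag{3.1}$$
and the skeleton sums are at least $2^{5\theta m}$ on the event of that lemma.

**Proposition 3.1.** *If $q>0$, there is $\rho$ such that* (H$_n$) *holds for all $n$.*

*Proof.* We shall take $i$ large, and then $\rho$ large depending on $i$. Put $K=\lceil(\log\rho)^{3/2}\rceil$. Constants do not depend on $i$ or $\rho$. For large $\rho$, (H$_n$) holds for $n\le i$. Let $n>i$ and assume it for all smaller values.

We measure how hard it is to reach a point by
$$\psi(z)=\max_{i\le m\le n}\log^+\Big(\frac{a_{n-m}}{a_n}e^{\xi h_{i,m}(z)}2^{3\theta m}\Big).$$
Thus
$$w_m(z)\le a_ne^{\psi(z)+\xi h_i(z)}2^{-3\theta m}\qquad(m\ge i).\tag{3.2}$$
Let $x,y\in\mathbb L_i\cap B(0,2)$, $r_i=i^32^{-i}$ and $\tau\in[3r_i,7r_i]$. Define $F_\tau$ as the smaller of $K$ and
$$\inf_\Gamma\Big[\log\Big(1+\frac{\ell_n(\Gamma)}{a_n}\Big)+\sqrt K\big(\psi(\Gamma(0))+\psi(\Gamma(1))\big)+K\big(\max_{z\in\Gamma}|z|-3\big)_+\Big],$$
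where $\Gamma$ runs from $\partial B(x,\tau)$ to $\partial B(y,\tau)$. If $F_\tau<K$, a minimizer exists and lies in $B(0,4)$. Let $F$ be the average of $F_\tau$ over $\tau$.

**Sublemma 3.2.** *There are deterministic $x,y$ with $|x-y|\ge\frac13$ such that $\mathbb P(F\le3\sqrt K)\ge p:=2^{-Ci}$.*

*Subproof.* With probability at least $\delta/2$, both $X_n\le a_n$ and the event of Lemma 2.3 for $m=i$ hold. Take a crossing realizing $X_n$, and subpaths of it crossing $\{1\le|z|\le\frac54\}$ and $\{\frac74\le|z|\le2\}$. By the bound on the skeleton sums, each subpath has a piece, starting at some $z_j$, of length at most $a_n2^{-5\theta i}e^{\xi h_i(z_j)}$. Let $x,y$ be the points of $\mathbb L_i$ nearest to these two starting points.

Apply Lemma 2.2 to the first piece with $v=x$, $\alpha=r_i$ and $\beta=9r_i$. Using $\log^+a\le a$, the average over $\tau$ of the maximum of $\psi$ on the piece's intersection with $\partial B(x,\tau)$ is at most
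$$\sum_{m\ge i}e^{3m^{3/4}}2^{i-m}2^{-5\theta i}2^{3\theta m}\le\sum_{m\ge i}e^{3m^{3/4}}2^{-2\theta m}\le1.$$
The same holds at $y$. Hence $F\le\log2+2\sqrt K$. There are at most $2^{Ci}$ pairs $(x,y)$, so one of them works with probability at least $2^{-Ci}$. ∎

Fix this pair. Let $\mathcal F_k$ be generated by the layers $k,k+1,\dots$

**Sublemma 3.3.** *If $\rho$ is large, then $\operatorname{Var}\mathbb E[F\mid\mathcal F_{K+1}]\le p/4$.*

*Subproof.* Fix $K<k\le n$. Tile space by cubes $V$ of side $2^{-k}$, and let $V^+=V+B(0,b2^{1-k})$. Let $G_V$ and $G_{V,\tau}$ be the norms of the gradients of the Lipschitz functions $F$ and $F_\tau$ with respect to layer $k$ above $V$.

If $F_\tau=K$, then $G_{V,\tau}=0$. Otherwise let $\Gamma$ be a minimizer, and put $\mu(A)=\ell_n(\Gamma\cap A)/(a_n+\ell_n(\Gamma))$. Using $\Gamma$ as a competitor for the shifted noise, (1.1) gives almost surely
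$$G_{V,\tau}\le\xi\mu(V^+)+\xi\sqrt K\big(1_{\Gamma(0)\in V^+}+1_{\Gamma(1)\in V^+}\big).\tag{3.3}$$
Hence $\sum_VG_V\le C\sqrt K$. For fixed $V$, the indicators vanish except for a fraction $C2^{i-k}$ of the $\tau$.

We now bound $\mu(V^+)$. Let $v$ be the center of $V$, which we may assume lies in $B(0,5)$. Put $r=2^{-(1-\varepsilon)k}$ for a small constant $\varepsilon\le\theta$. Let $\mathcal C_V$ be the event that $e^{\xi h_{k-1}}\le2^{\theta k}$ on $B(v,2r)$ and $e^{\xi h_i}\le2^{\theta k}$ on $B(0,4)$. It is independent of $\mathcal F_k$. A Gaussian union bound gives $\mathbb P(\mathcal C_V^c)\le2^{-ck}$ if $\varepsilon$ is small.

Assume that $\mathcal C_V$ holds, that $(0,0)$ is $(10,k-1)$-regular, and that $\Gamma$ meets $B(v,r)$. There is a point $z\in\Gamma\cap B(v,2r)$, no later than the first visit to $B(v,r)$, with
$$\sum_{m\ge k-1}e^{m^{3/4}}w_m(z)\le2^{-ck}(a_n+\ell_n(\Gamma)).$$
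If $\Gamma(0)\in B(v,2r)$, take $z=\Gamma(0)$ and use (3.2) with $\psi(z)\le\sqrt K$. Otherwise apply Lemma 2.2 to the part of $\Gamma$ before its first visit to $B(v,r)$, with $\alpha=r$ and $\beta=2r$. Choose $z'$ in the same way, no earlier than the last visit.

By Lemma 2.1(3), (4) and by (3.1), $z$ and $z'$ are joined in $B(v,3r)$ at cost at most $\rho2^{-ck}(a_n+\ell_n(\Gamma))$. Replace the part of $\Gamma$ between them by this connection. The endpoints are unchanged, and the last term in the definition of $F_\tau$ grows by at most $4Kr$. Minimality therefore gives
$$\mu(V^+)\le\mu(B(v,r))\le\rho2^{-ck}+4Kr.$$

Together with (2.1) and (3.3), this yields
$$\mathbb E\max_V\mathbb E[G_V\mid\mathcal F_k]\le CK2^i\rho2^{-ck}.$$
Apply the Poincaré inequality to one layer at a time:
$$\operatorname{Var}\mathbb E[F\mid\mathcal F_{K+1}]\le\sum_{k=K+1}^n\mathbb E\sum_V\mathbb E[G_V\mid\mathcal F_k]^2\le CK^{3/2}2^i\rho2^{-cK}.$$
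This tends to 0 as $\rho\to\infty$. ∎

Next, $F$ is $C\sqrt K$-Lipschitz in the first $K$ layers. For the logarithmic term this follows from (1.1) and Cauchy–Schwarz. For the $\psi$ terms, (1.1) shows that the average over $\tau$ of $\sup_{\partial B(x,\tau)}|f_m|^2$ is at most $C2^{i-m}\|\varphi\|^2$. So $\sum_{m>i}\sup_{\partial B(x,\tau)}|f_m|$ has average at most $C\|\varphi\|$, and likewise at $y$.

Gaussian concentration given $\mathcal F_{K+1}$, together with Sublemma 3.3, now gives
$$\mathbb P\big(|F-\mathbb EF|>C\sqrt{Ki}\big)\le p/2.$$
By Sublemma 3.2, $\mathbb EF\le C\sqrt{Ki}$. So with probability at least $1-p/2$, some $F_\tau$ is at most $C\sqrt{Ki}<K$. Its minimizer lies in $B(0,4)$, has length at most $a_ne^{C\sqrt{Ki}}$, and has $\psi\le C\sqrt i$ at both ends.

With probability tending to 1 as $i\to\infty$, the pair $(0,0)$ is $(10,i)$-regular and $\xi|h_m(x)|,\xi|h_m(y)|\le m^{3/4}$ for all $m\ge i$. On this event, Lemma 2.1, (3.1) and (3.2) join $x$ and $y$ to the ends of the minimizer at cost at most $\rho a_n2^{-\theta i}$ each. Hence
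$$D_n(x,y;B(0,5))\le a_n\big(e^{C\sqrt{Ki}}+2\rho2^{-\theta i}\big)$$
with probability tending to 1 as $i\to\infty$, uniformly in $n$ and in $\rho\geq\rho(i)$.

The Euclidean distance $s$ between $x$ and $y$ lies in $[\frac13,4\sqrt d]$. Every point of $B(0,1)$ is reached from 0 by $N_0$ steps of Euclidean length exactly $s$. By isometry invariance the last estimate applies to each step, and the connections stay in $B(0,R_0)$. Choose $i$ so that the total failure probability is at most $\delta$ and $2N_02^{-\theta i}\le\frac12$. Since $\sqrt K=o(\log\rho)$, we may then choose $\rho$ with $N_0e^{C\sqrt{Ki}}\le\rho/2$. This proves (H$_n$). ∎

**Theorem 2.** *If $Q>0$, then $q=\xi Q$, and the following hold uniformly in $n$.*

1. *For $x,y$ in a connected open set $U$, $D_n(x,y;U)/a_n$ is tight. For each $r>0$, $D_n(x,x';B(x,r))/a_n\to0$ in probability as $x'\to x$.*
2. *For each $R$, $a_n/\inf\ell_n(P)$ is tight, where $P\subset B(0,R)$ has diameter at least $1/R$. Also $D_n(B(0,R),\partial B(0,R'))/a_n\to\infty$ in probability as $R'\to\infty$.*
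3. *For every $\varepsilon>0$ and $0\le m\le n$,*
$$C_\varepsilon^{-1}2^{(q-\varepsilon)m}\le a_n/a_{n-m}\le C_\varepsilon2^{(q+\varepsilon)m}.$$

*Proof.* Assume first that $q>0$, so that Section 2 applies to every $n$.

Statement (1) follows from (2.1), (3.1) and Lemma 2.1(3), (4), because $h_m(x)=o(m)$ at a fixed point. For its first part use a polygon in $U$. For its second take $t$ with $2^{-t}$ comparable to $|x-x'|$.

Joining $\pi_t(0)$ to $\pi_t(3e_1)$ shows that $a_n\le C(t)a_{n-t}$ for large $t$. With Lemma 2.1(2) this gives the first part of (2). For the second, call a site of $\mathbb Z^d$ open if the copy of $X_n$ around it is at least $a_n$. With probability tending to 1, closed clusters in $B(0,R')$ have diameter less than $\sqrt{R'}$. A path to $\partial B(0,R')$ then crosses at least $c\sqrt{R'}$ disjoint shells around open sites.

By (1) and (2), $a_n=2^{\xi Qn+o(n)}$ and $q=\xi Q$.

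For large $m$, the lower bound in (3) is Lemma 2.3. For the upper bound, take a path from 0 to $3e_1$ in $B(0,4)$ with $\ell_m\le2^{qm+o(m)}$. One exists with probability tending to 1. Joining the hubs of its $m$-skeleton by Lemma 2.1(4) gives $X_n\le2^{qm+o(m)}a_{n-m}$ with probability tending to 1. Bounded $m$ are handled by writing $a_n/a_{n-m}$ as the quotient of $a_{n+m_0}/a_{n-m}$ and $a_{n+m_0}/a_n$.

It remains to show that $Q>0$ implies $q>0$. Let $\xi_0>0$ be the first zero of $q$, if there is one. We have shown that $q=\xi Q$ on $(0,\xi_0)$, so $Q(\xi_0)=0$ by continuity. As $Q$ is non-increasing, $Q(\xi)>0$ forces $\xi<\xi_0$. ∎

## 4. Quasi-loops

From now on $Q>0$ and $\rho$ is fixed. **Lengths, distances and weights are divided by $a_n$**, and we write $D=D_n/a_n$. Geodesics exist by Theorem 2(2). When two cutoffs $n,n'$ are present, primes refer to $n'$, and a site is open if it is open for both. The choice of $\delta$ allows this.

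**Lemma 4.1** (Wiener shell test). *For all large $t$ and every $R$, the following holds with probability tending to 1 as $K\to\infty$, uniformly in the cutoffs. For every $z\in B(0,R)$, for all but $K/100$ of the $k\in(K,2K]$, the pair $(y,k)$ is $(100,t)$-regular for every $y\in B(z,2^{-k})$.*

*Proof.* It suffices to treat $z\in\mathbb L_{3K}$, with $(z,k)$ required to be $(102,t)$-regular, and to bound the failure probability for one $z$ by $C2^{-4dK}$.

Let $S_m$ be the largest $u\ge t$ such that $|g_m|+2^{-m}|\nabla g_m|>u^{2/3}$ somewhere in $B(z,102\cdot2^{u-m})$, or 0 if there is none. The $S_m$ are independent. If (R2) fails for $k$ at layer $m$, then $S_m\ge\max(t,|m-k|)$.

Suppose (R1) fails for $k$ at level $m=k+u$. The closed set has a point at distance at least $u^22^{-m}/2$ from $z$. So for some $l$ with $u^2/4\le2^{m-l}\le2^{u+7}$, the shell $\{2^{-l-1}\le|\cdot-z|\le2^{-l+2}\}$ contains a closed $*$-connected subset of $\mathbb L_m$ of diameter at least $u^2/8$ steps. Here $|l-k|\le u$. Let $S'_l$ be the largest $u\ge t$ for which this happens for some such $m$, or 0. For large $t$, $S_l'$ is determined by the noise above a slightly larger shell. Hence the $S'_l$ are independent along each residue class modulo 6.

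Both $S_l$ and $S_l'$ are at least $u\ge t$ with probability at most $e^{-cu^{4/3}}$. Indices $l>3K$ affect some $k\le2K$ with probability at most $Ce^{-cK^{4/3}}$. The other indices spoil at most $3\sum_{l\le3K}(S_l+S_l')$ values of $k$. For large $t$, the exponential Markov inequality bounds this by $K/100$ outside probability $C2^{-4dK}$. ∎

Fix such a $t$. *Regular* now means $(100,t)$-regular, and constants may depend on $t$ and $\rho$.

**Lemma 4.2.** *Let $(y,k)$ be regular with $k\le n$. Put $B_\alpha=B(y,\alpha2^{-k})$ and $w=w_k(y)$.*

1. *A path meeting $B_{30}$, of diameter at least $\eta2^{-k}$, has length at least $c(\eta)w$. Here $c(\eta)>0$ is non-decreasing.*
2. *For $x\notin B_{30}$ and $z\in B_{20}$, $D(x,\pi_{k+t}(z))\le D(x,B_{10})+Cw$.*
3. *A geodesic with both ends outside $B_{30}$ has length at most $Cw$ between its first and last visits to $B_{10}$.*

In words, a regular cube looks from outside like a set of diameter $Cw$, even if it contains very remote points.

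*Proof.* By (R2) and Theorem 2(3), $e^{-Cu^2}w\le w_{k+u}\le e^{Cu^2}w$ on $B_{99}$ for $u\ge t$. With Lemma 2.1(2) this gives (1).

For (2), Lemma 2.1(4) reduces us to $p=\pi_{k+t}(y)$. Put $\phi(\alpha)=D(x,p)-D(x,B_\alpha)\ge0$, and let $10\le\alpha<\beta\le20$. A geodesic from $x$ to $B_\alpha$ has length at most $\phi(\beta)-\phi(\alpha)\le\phi(\beta)$ after it first reaches $B_\beta$.

Let $u=t+\lceil C\log(20/(\beta-\alpha))\rceil$. By Lemmas 2.2 and 2.1(3), this part of the geodesic contains a point $z$ with $D(z,\pi_{k+u}(z))\le\frac12\phi(\beta)$. Also $D(\pi_{k+u}(z),p)\le e^{Cu^2}w$, by Lemma 2.1(3), (4). Since $D(x,z)\le D(x,B_\alpha)$,
$$\phi(\alpha)\le\tfrac12\phi(\beta)+e^{Cu^2}w.$$
Iterate along radii starting at 10, with increments $5/l^2$. As $\phi(20)<\infty$, we get
$$\phi(10)\le\sum_{l\ge1}2^{1-l}e^{C(1+\log l)^2}w\le Cw.$$
Statement (3) follows by applying (2) to both ends of the geodesic. ∎

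**Lemma 4.3.** *Suppose $(z,m)$ is regular for at least half of the $m\in(k,k+K]$, where $k+K\le n$. Suppose some path of length at most $L$ joins $B=B(z,2^{-k-K})$ to the complement of $B(z,2^{1-k})$. Let $V$ be a cube of side at least $2^{-k}$ that meets $B$. Then there is $p\in\mathbb L_{k+K+t}\cap B(z,2^{1-k})$, in the interior of $V$, such that*
$$D(x,p)\le D(x,B)+CL/K\qquad\text{for all }x\notin B(z,30\cdot2^{-k}).$$
*In particular, for any two such points $x,x'$,*
$$D(x,x')\le D(x,B)+D(B,x')+CL/K.\tag{4.1}$$

*Proof.* The path crosses the shells $\{2^{-m}<|\cdot-z|<2^{1-m}\}$, which are disjoint. By Lemma 4.2(1), some regular $m$ has $w_m(z)\le CL/K$. Choose $z_1\in B(z,2^{1-m})$ with $B(z_1,2^{-m}/4)\subset V$. Apply Lemma 4.2(2) with $p=\pi_{m+t}(z_1)$. ∎

Suppose in addition that $z=P(s)$ lies on a geodesic $P:[0,\ell]\to\mathbb R^d$ from $x$ to $x'$, parametrized by length. Then (4.1) gives
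$$D(x,B)\ge s-CL/K,\qquad D(B,x')\ge\ell-s-CL/K.\tag{4.2}$$
So $P$ cannot visit $B$ at times far from $s$. This is the absence of quasi-loops.

**Corollary 4.4.** *Fix $x\ne x'$ and disjoint closed cubes $V,V'$. Let $n\to\infty$, and then $r\to0$ and $J\to\infty$. Then, in probability,*
$$D(x,x')-D(B(x,r),B(x',r))\to0,\qquad D(V\cap\mathbb L_J,V'\cap\mathbb L_J)-D(V,V')\to0.$$

*Proof.* For the first limit, apply Lemma 4.2(2) at a regular scale $k\in(K,2K]$ around $x$, and then around $x'$. At a fixed point $x$, both $w_k(x)$ and the bound of Lemma 2.1(3) on $D(x,\pi_{k+t}(x))$ tend to 0 in probability, uniformly over these $k$. For the second limit, apply Lemma 4.3 at the two ends of a geodesic from $V$ to $V'$. ∎

## 5. Comparing two meshes

Let $n,n'\to\infty$ along any two sequences. By Theorem 2 we may pass to a subsequence along which $(D(x,x'),D'(x,x'))$ converges in law, jointly for all dyadic $x\ne x'$. The limit $(\mathbf D,\mathbf D')$ takes positive finite values. Let $c_*$ and $C_*$ be the best deterministic constants such that $c_*\mathbf D\le\mathbf D'\le C_*\mathbf D$ almost surely.

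### 5.1. Comparison up to constants

**Proposition 5.1.** $0<c_*\le C_*<\infty$.

*Proof.* For $m\le n\wedge n'$ the ratio $\kappa_m=w'_m/w_m$ is deterministic. Theorem 2(3) gives $\kappa_m\le C2^{|m-k|/8}\kappa_k$. Take $K$ large, $J$ much larger than $K$, and $n,n'\ge J$. Let $\kappa$ be a median of $\{\kappa_k:K<k\le2K\}$. Define
$$U_k(z)=\sum_{m=k+t}^J2^{(m-k)/8}w_m'(z),$$
which decreases in $k$. If $(y,k)$ is regular and $z,z'\in B(y,2^{1-k})$, Lemma 2.1 gives
$$D'(\pi_J(z),\pi_J(z'))\le C(U_k(z)+U_k(z')).\tag{5.1}$$
The hub $\pi_J(z)$ does not depend on which such pair $(y,k)$ is used. Indeed, for large $J$ each of the regular cubes contains all closed clusters relevant to its definition.

Fix dyadic $x\neq x'$ and a small $r>0$. Let $P$ be a $D$-geodesic from $x$ to $x'$, of length $\ell$. With high probability, Lemma 4.1 applies at all its points. We shall cut $P$ at a finite set of *marks*.

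Apply Lemma 2.2 with base pair $(0,0)$ to the shells of radii $r/4$ and $r/2$ around $x$ and $x'$. With probability tending to 1 as $K\to\infty$, it gives two spheres on which all points of $P$ satisfy $U_K\le C2^{-K/4}\ell/r$. Mark the last visit of $P$ to the first sphere, and its next visit to the second. The arc between these marks is the initial *gap*.

Now go through the $k\in(K,2K]$ with $\kappa_k\le\kappa$, in increasing order. As long as the interior of some gap contains a point $y$ with $(y,k)$ regular, do the following. Follow $P$ from $y$ in each direction, until reaching either the end of the gap or $\partial B(y,2^{1-k})$.

- In the first case, use the existing mark.
- In the second case, the arc just followed has length at most $Cw_k(y)$, by Lemma 4.2(3). Lemma 2.2 gives a point $z$ on it with $|z-y|\ge2^{-k}$ and $w_m(z)\le C2^{-(m-k)/2}w_k(y)$ for all $m\ge k+t$. Mark $z$. By Lemma 4.2(1), $U_k(z)\le C\kappa w_k(y)$ is at most $C\kappa$ times the length of $P$ between $y$ and $z$.

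Remove from the gap the arc between the two marks used. Each step either removes a whole gap or removes an arc of diameter at least $2^{-k}$, so the procedure ends. No gap survives, because every point is regular at some scale with $\kappa_k\le\kappa$.

Apply (5.1) to each removed arc. A mark is used at most twice, and never at a coarser scale than the one at which it was created. The arcs charged for new marks are disjoint. Hence
$$D'(B(x,r),B(x',r))\le C\kappa\ell+C2^{-K/4}\ell/r.$$
By Corollary 4.4, for any $\varepsilon>0$ we get $D'(x,x')\le C\kappa D(x,x')+\varepsilon$ with probability at least $1-\varepsilon$, for large $K$ and then large $n,n'$. Symmetrically, $D\le C\kappa^{-1}D'+\varepsilon$.

For the pair $(0,e_1)$, these inequalities and Theorem 2 bound $\kappa$ above and below by constants. Using them for all pairs proves the proposition. ∎

### 5.2. Changing one cube

Suppose that $c_*<C_*$. Fix dyadic $x\ne x'$, and let $P$ be a measurably chosen $D$-geodesic between them, parametrized by length. For $y\in\mathbb L_k$ define the *deficit*
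$$\Delta(y,k)=\sup\Big[C_*(\tau^+-\tau^-)-C_*D(P(\tau^-),p_1)-D'(p_1,p_2)-C_*D(p_2,P(\tau^+))\Big]_+.$$
The supremum is over arcs $P[\tau^-,\tau^+]$ and points $p_1,p_2\in\mathbb L_{k+J}$, all in $B(y,9\cdot2^{-k})$. It is 0 if there is no such arc. The deficit records how much the cube saves relative to the bound $D'\le C_*D$.

**Lemma 5.2.** *Given $\delta_1>0$, there are $J,M$ and $c>0$ with the following property for all $k$ and $n,n'\ge k+2J$. It may be necessary to exchange $D$ with $D'$ and $C_*$ with $1/c_*$; this choice depends only on $k,n,n'$.*

*For each $y\in\mathbb L_k$ there are:*

- *an event $\mathcal U(y,k)$ of probability at least $1-\delta_1$, determined by the noise above $\{2\le2^k|z-y|\le10\}$;*
- *a deterministic set of at most $M$ shifts $\varphi$, each of norm at most $M$. Each leaves $h_k$ unchanged, and adds to $h_n$ and $h_{n'}$ one and the same function $f\le0$, supported in $B(y,9\cdot2^{-k})$.*

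*Suppose $(y,k)$ is regular, $\mathcal U(y,k)$ holds, $x,x'\notin B(y,30\cdot2^{-k})$, and $P$ meets $B(y,2^{-k})$. Then one of these shifts satisfies $|W(\varphi)|\le M$, and the deficit for the noise $W+\varphi$ is at least $c\,w_k(y)$.*

*Proof.* Measure Euclidean distances in units of $2^{-k}$, and lengths in units of $w_k(y)$. We build $\mathcal U$ from finitely many requirements. Each is imposed for both cutoffs and for all possible values of the choices made so far. Three kinds need comment.

- *Upper bounds on internal distances in the shell.* By regularity, lengths there are comparable to those computed from $h_{k+t,n}$ and normalized by $a_{n-k}$. We impose the bound on the latter, to which Theorem 2 applies by scaling.
- *The condition $\mathcal W(K)$*, that each point of $\{3\le|z-y|\le9\}$ is regular at half of the scales in $(k+K,k+2K]$. For large $K$, the part of (R2) concerning layers up to $k+t$ follows from the regularity of $(y,k)$. The rest is determined by the noise above the shell, and has probability tending to 1 by Lemma 4.1 and scaling.
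- *Bounds on $|W(\varphi)|$*, which hold with high probability for large $M$.

All small parameters below are powers of 2. The function $c(\cdot)$ is that of Lemma 4.2(1).

**Step 1: two arcs.** Put $g=c(\frac12)$. The length of $P$ in $B(y,10)$ is at most $C$. So, by (4.2), $\mathcal W(K_1)$ for large $K_1$ gives $\eta<\frac1{10}$ such that
$$D(x,B(P(s),\eta))\ge s-\tfrac g{10},\qquad D(B(P(s),\eta),x')\ge\ell-s-\tfrac g{10}\tag{5.2}$$
whenever $3\le|P(s)-y|\le9$. Here $\ell=D(x,x')$.

Put $r=\eta/4$. Choose $o\in\frac r2\mathbb Z^d$ within $r/2$ of a point of $P\cap\partial B(y,6)$, and let $O=B(o,r)$. Let $s_1,s_2$ be the first and last times of $P$ in $O$. Follow $P$ backwards from $s_1$ and forwards from $s_2$ until $\partial B(o,1)$. This gives arcs $P_1=P[s_0,s_1]$ and $P_2=P[s_2,s_3]$, whose lengths $g_1,g_2$ lie in $[g,C]$.

Since $s_2-s_1\ge c(r/2)$, a second use of (4.2), with $\mathcal W(K_2)$, shows that the Euclidean distance between $P_1$ and $P_2$ is at least a constant $\eta_0$.

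**Step 2: two cubes.** Choose $N$ with $2^{-N}$ times the number of possible $o$ small compared with $\delta_1$. For a small $\sigma$, place $N$ dyadic *candidates* $v$ in $B(o,r/4)$, at mutual distances at least $4\sigma$. Write $\mathbf 1=(1,\dots,1)$.

For any candidate, extend $P_1$ to $v-\sigma\mathbf 1$ and $P_2$ to $v+\sigma\mathbf 1$ by disjoint curves in $O$, avoiding the interior of $B(v,\sigma)$. This is possible for all $d\ge2$. By compactness of the set of possible $(P(s_1),P(s_2))$, there is a constant $\eta_1\le\sigma/2$ with the following property. The extended curves can be chosen $10\eta_1$ apart, with the first $10\eta_1$ away from $v+[0,\sigma]^d$ and the second $10\eta_1$ away from $v-[0,\sigma]^d$.

Put $m_*=(c_*+C_*)/2$ and $m'=(m_*+C_*)/2$. Choose $j>t$ with $b2^{-j}<\sigma$. By (R2), there is $\sigma_1<\eta_1$ such that $e^{\xi h_{k+j}}$ varies on $B(v,\sigma_1)$ by a factor of at most $m'/m_*$. Choose it also to satisfy the corresponding condition after the exchange. By Theorem 2(1), choose $\sigma_2<\sigma_1/2$ so small that we may require
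$$D\big(v-\sigma_2\mathbf 1,v+\sigma_2\mathbf 1;B(v,\sigma_1)\big)\le c(\sigma_1/2)/10.$$

Put $V_1=v-[\sigma_2,\sigma]^d$ and $V_2=v+[\sigma_2,\sigma]^d$. Let $A_i$ be the union of $V_i$ and the closed grid cubes of side $\eta_1$ that meet the $i$-th extended curve. Its interior is connected, and there are boundedly many possible pairs $(A_1,A_2)$.

**Step 3: choosing the candidate.** Let $\varepsilon$ be a small multiple of $c(\sigma_2)$, depending on $c_*$ and $C_*$. Impose $\mathcal W(K_3)$, with $K_3$ so large that $100\cdot2^{-K_3}<\sigma_2$ and the errors in Lemma 4.3 below are at most $\varepsilon$. Put $\eta_2=2^{-2K_3}$, and let a superscript $+$ denote the $\eta_2$-neighborhood. Choose $J\ge2K_3+t$ with $b2^{1-J}\le\eta_2/2$. Let $Z_i$ be the set of points of $\mathbb L_{k+J}$ in the interior of $V_i$.

Put $\beta=D(V_1^+,V_2^+)$. Then $c(\sigma_2)\le\beta\le c(\sigma_1/2)/10$. A path from $A_1^+$ to $A_2^+$ either joins $V_1^+$ to $V_2^+$ or has diameter at least $\eta_1$. So also $\beta=D(A_1^+,A_2^+)$.

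Lemma 4.3, applied at both ends of a geodesic realizing $\beta$, gives $D(Z_1,Z_2)\le\beta+2\varepsilon$. A path this short has diameter less than $\sigma_1/2$. If it joins $V_1$ to $V_2$, it therefore stays in $B(v,\sigma_1)$. Thus
$$D(Z_1,Z_2;B(v,\sigma_1))\le\beta+2\varepsilon.\tag{5.3}$$

Let $\mathcal R_v$ be the ratio $D'(Z_1,Z_2;B(v,\sigma_1))/D(Z_1,Z_2;B(v,\sigma_1))$, computed with the first $k+j$ layers deleted. For fixed $o$ these $N$ variables are independent, and their common law depends only on $k,n,n'$. Either $\mathbb P(\mathcal R_v\le m_*)\ge\frac12$ or $\mathbb P(\mathcal R_v\ge m_*)\ge\frac12$. In the second case we exchange the two metrics, so assume the first.

We require that every $o$ have a candidate with $\mathcal R_v\le m_*$, and we use that candidate. By (5.3) and the choice of $\sigma_1$, there are $p_i\in Z_i$ with
$$D'(p_1,p_2)\le m'(\beta+2\varepsilon).\tag{5.4}$$

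**Step 4: the shift.** By Theorem 2(1), we may require that any two points of $\mathbb L_{k+J}$ in the interior of the same $A_i$ be joined there at cost at most a constant $M_1$. Choose $H$ with $e^{-\xi H}M_1\le\varepsilon$ and $e^{-\xi H}(g_1+g_2)\le g/10$.

Let $\varphi$ be a negative multiple of the indicator of layer $k+J$ above the $\eta_2/2$-neighborhood of $A_1\cup A_2$. Choose the multiple so that $f=-H$ on $A_1\cup A_2$. Then $f\le0$, and $f=0$ outside $A_1^+\cup A_2^+$. By scaling, $\|\varphi\|$ is bounded independently of $k$. We require $|W(\varphi)|\le M$ for all these shifts. This completes the definition of $\mathcal U$.

**Step 5: the new geodesic.** Write $D_f$ for the shifted metric, and let $\tilde P$ be any $D_f$-geodesic from $x$ to $x'$. The path $P$ shows that
$$D_f(x,x')\le\ell-g_1-g_2+g/10.$$
Every point of $A_1^+$ is within $\eta$ of $P_1$. By (5.2), a path avoiding $A_2^+$ therefore has $D_f$-length at least $\ell-g_1-g/5$, which is larger. So $\tilde P$ visits $A_2^+$, and similarly $A_1^+$.

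Let $\tau_1,\tau_2$ be its first and last times in $A_1^+\cup A_2^+$. Between them it crosses from one set to the other where $f=0$, so $\tau_2-\tau_1\ge\beta$.

Let $z=\tilde P(\tau_1)\in A_i^+$, and let $\tau^-$ be the last time before $\tau_1$ at distance $\frac12$ from $z$. Put $B=B(y,10)$. We have $\tau^-\ge D(x,B)$, and
$$\tau_1+D(B,x')\le\ell\le D(x,B)+D(B,x')+C$$
by Lemma 4.2(2). Thus $\tau_1-\tau^-\le C$. Apply Lemma 4.3 at $z$, with a cube of $A_i$, and then continue inside $A_i$. This gives
$$D_f(\tilde P(\tau^-),p_i)\le\tau_1-\tau^-+2\varepsilon.$$
In the same way, if $\tilde P(\tau_2)\in A_{i'}^+$, we find $\tau^+$ with $D_f(p_{i'},\tilde P(\tau^+))\le\tau^+-\tau_2+2\varepsilon$.

Since $\tilde P$ is a geodesic,
$$\beta\le\tau_2-\tau_1\le D_f(p_i,p_{i'})+4\varepsilon.$$
Hence $i\ne i'$. By (5.3), $D_f(p_1,p_2)\le\beta+4\varepsilon$, so $\tau_2-\tau_1<g$. Consequently $\tilde P[\tau_1,\tau_2]$ cannot cross $\{8\le|z-y|\le9\}$, and $\tilde P[\tau^-,\tau^+]\subset B(y,9)$.

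Finally $D'_f\le D'$, so by (5.4) the deficit after the shift is at least
$$C_*(\beta-4\varepsilon)-m'(\beta+2\varepsilon).$$
For our choice of $\varepsilon$, this is at least a positive constant. ∎

### 5.3. Summing over the cubes

**Proposition 5.3.** $c_*=C_*$.

*Proof.* Suppose not. Let $y_k(z)\in\mathbb L_k$ be the lower corner of the half-open dyadic cube containing $z$. The events $\mathcal U(y_k(z),k)$ are independent along residue classes of $k$ modulo 4. For $k\le2K$ they depend on $z$ only through $y_{2K}(z)$. Choose $\delta_1$ so small that, with probability tending to 1 as $K\to\infty$, at most $K/100$ of them fail for $k\in(K,2K]$, for every $z$ in a given bounded set.

For each $K,n,n'$, at least half of these $k$ make the same choice in Lemma 5.2. Pass to subsequences, and exchange the metrics if necessary. We may then assume, for arbitrarily large $K$, that no exchange is needed for a set $\mathcal I$ of at least $K/2$ scales.

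Abbreviate $D=D(x,x')$ and $D'=D'(x,x')$. For $\nu\in(0,C_*)$, $L>0$ and $s\ge0$, put
$$T_s=\{D'>(C_*-\nu)D+s,\ D<L,\ D'<L\}.$$
Let $\mathcal G$ be the event that all of the following hold:

- $P\subset B(0,R)$ and $D(B(x,r),B(x',r))\ge D/2$;
- the conclusion of Lemma 4.1 holds on $B(0,R+1)$, for $K$ and for $\lfloor K/4\rfloor$;
- the above bound on the failures of $\mathcal U$ holds on $B(0,R)$.

By choosing $R,r$, then $K$, then $n,n'$, we can make $\mathbb P(\mathcal G)$ as close to 1 as we wish. Consider only $y\in\mathbb L_k\cap B(0,R+1)$ at distance at least $r/2$ from $x$ and $x'$. Let $E(y,k)$ be the event that the hypotheses in the last paragraph of Lemma 5.2 hold. We need three estimates.

*These cubes carry the length.* On $\mathcal G$, each point $z$ of $P$ outside $B(x,r)\cup B(x',r)$ has $E(y_k(z),k)$ for at least $K/4$ scales in $\mathcal I$. By Lemma 4.2(3),
$$\sum_{k\in\mathcal I}\sum_yw_k(y)1_{E(y,k)}\ge cKD\qquad\text{on }\mathcal G.\tag{5.5}$$

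*One cube has little influence.* A shift lowers both distances. With $B=B(y,9\cdot2^{-k})$, the new value of $D'$ is at least $\min\{D',D'(x,B)+D'(B,x')\}$. On $\mathcal G\cap T_s$, apply (4.1) to $D'$ with the scales $(\lfloor K/4\rfloor,2\lfloor K/4\rfloor]$. It shows that this minimum is at least $D'-CL/K$. So for $s>0$ and large $K$, the shifted noise lies in $T_0$.

The Cameron–Martin formula reads $\mathbb E[G(W+\varphi)e^{-W(\varphi)-\|\varphi\|^2/2}]=\mathbb E[G(W)]$. With Lemma 5.2 it gives
$$\mathbb E\big[w_k(y);E(y,k)\cap\mathcal G\cap T_s\big]\le C\,\mathbb E[\Delta(y,k);T_0].\tag{5.6}$$

*The deficits add.* Split $\mathbb L_k$ into boundedly many classes, within each of which the cubes $B(y,9\cdot2^{-k})$ are disjoint. In one class, the arcs defining the positive deficits are disjoint. Order them along $P$, and go from $x$ to $x'$ through their points $p_1,p_2$. Between consecutive arcs use $D'\le C_*D+o(1)$. For fixed $K$ this concerns finitely many dyadic pairs, so it holds in probability as $n,n'\to\infty$. The triangle inequality gives
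$$\sum_y\Delta(y,k)\le C(C_*D-D')+o(1).\tag{5.7}$$
The left side is also at most $CC_*D$, which is bounded on $T_0$.

Combining (5.5)–(5.7) and dividing by $K$,
$$c\,\mathbb E[D;\mathcal G\cap T_s]\le C\nu\,\mathbb E[D;T_0]+o(1).$$
The constants do not depend on $x,x',R,r,K,L$ or $s$.

Choose $\nu\in(c/4C,c/2C)$ and $L$ so that the boundary of $T_0$ is null for the limit law. Let $n,n'\to\infty$, then $\mathbb P(\mathcal G)\to1$, then $s\to0$. We find that $T_0$ has probability zero for the limit law. Letting $L\to\infty$ gives
$$\mathbf D'(x,x')\le(C_*-c/4C)\,\mathbf D(x,x')$$
almost surely, for every dyadic pair. This contradicts the definition of $C_*$. ∎

## 6. The limit process

**Lemma 6.1.** *Every subsequential limit in law of $D(0,e_1)$ has a unique median.*

*Proof.* Otherwise its support has a gap $(\alpha,\beta)$, with $\beta$ in the support. For small $\varepsilon$ and large $R$, the event that $|D(0,e_1)-\beta|<\varepsilon$ and a geodesic stays in $B(0,R)$ has probability bounded below.

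Shift the first layer so as to add a function $f$ with $-a\le f\le0$ and $f=-a$ on $B(0,R)$. On this event the shift multiplies $D(0,e_1)$ by exactly $e^{-\xi a}$. For suitable $a$ and $\varepsilon$, the result lies in a compact subinterval of the gap. By the Cameron–Martin formula that subinterval has probability bounded below, a contradiction. ∎

*Proof of Theorem 1.* Along the subsequence of Section 5 we have $\mathbf D'=C_*\mathbf D$. By Lemma 6.1, $\lambda_n/a_n$ and $\lambda_{n'}/a_{n'}$ converge to the medians of $\mathbf D(0,e_1)$ and $\mathbf D'(0,e_1)$, whose ratio is $C_*$. Hence
$$D_n(x,x')/\lambda_n-D_{n'}(x,x')/\lambda_{n'}\to0$$
in probability for all dyadic pairs. The sequences $n,n'$ were arbitrary, so $D_n(x,x')/\lambda_n$ is Cauchy in probability.

Theorem 2 gives $\lambda_n\asymp a_n$, and extends the convergence to any fixed pair of distinct points, with a positive finite limit. By Corollary 4.4, $D_n(V,V')/\lambda_n$ also converges in probability for all closed cubes $V,V'$ with dyadic corners. Call the limit $\mathcal D(V,V')$; it is 0 if the cubes meet. Define
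$$D_\infty(x,x')=\sup\{\mathcal D(V,V'):x\in\operatorname{int}V,\ x'\in\operatorname{int}V'\}.$$
This function is symmetric and lower semicontinuous, and vanishes on the diagonal. By Theorem 2(2) it is almost surely positive off the diagonal.

Every subsequence has a further subsequence along which the countably many cube distances converge almost surely. Along it, the first condition in the definition of the topology follows from the definition of $D_\infty$. The second follows by taking nearest pairs in slowly shrinking cubes. So $D_n/\lambda_n\to D_\infty$ in probability. By Corollary 4.4, $D_\infty$ agrees almost surely with the pointwise limit at any fixed pair.

It remains to prove the triangle inequality. Lemma 4.1 and (4.1) hold with probability tending to 1 as $K\to\infty$, uniformly in large $n$. So almost surely, for each $R$ and $L$, there are infinitely many $K$ for which
$$\mathcal D(V,V')\le\mathcal D(V,V'')+\mathcal D(V'',V')+CL/K.$$
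This holds for all dyadic cubes $V''\subset B(0,R)$ of side at most $2^{-2K}$, and all $V,V'$ at distance more than $31\cdot2^{-K}$ from $V''$, provided $\mathcal D(V,V'')<L$.

Given distinct $x,z,x'$ with $D_\infty(x,z)<L$, shrink $V''$ to $z$, and then $V$ to $x$ and $V'$ to $x'$. We obtain $D_\infty(x,x')\le D_\infty(x,z)+D_\infty(z,x')$. ∎

## References

[B] G. Beer, *Upper semicontinuous functions and the Stone approximation theorem*, J. Approx. Theory 34 (1982).

[Bo] V. I. Bogachev, *Gaussian Measures*, American Mathematical Society, 1998.

[CZ] A. A. Contreras Hip and Z. Zhuang, *Weak exponential metrics for high-dimensional log-correlated Gaussian fields*, arXiv:2512.06292.

[DDDF] J. Ding, J. Dubédat, A. Dunlap and H. Falconet, *Tightness of Liouville first passage percolation for $\gamma\in(0,2)$*, Publ. Math. IHÉS 132 (2020).

[DG1] J. Ding and E. Gwynne, *Tightness of supercritical Liouville first passage percolation*, J. Eur. Math. Soc. 25 (2023).

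[DG2] J. Ding and E. Gwynne, *Uniqueness of the critical and supercritical Liouville quantum gravity metrics*, Proc. London Math. Soc. 126 (2023).

[DG3] J. Ding and E. Gwynne, *Up-to-constants comparison of Liouville first passage percolation and Liouville quantum gravity*, Sci. China Math. 66 (2023).

[DGZ] J. Ding, E. Gwynne and Z. Zhuang, *Tightness of exponential metrics for log-correlated Gaussian fields in arbitrary dimension*, arXiv:2310.03996.

[DGZ2] J. Ding, E. Gwynne and Z. Zhuang, *Percolation of thick points of the log-correlated Gaussian field in high dimensions*, arXiv:2410.22075.

[DP] J.-D. Deuschel and A. Pisztora, *Surface order large deviations for high-density percolation*, Probab. Theory Related Fields 104 (1996).

[GG] M. Giaquinta and E. Giusti, *On the regularity of the minima of variational integrals*, Acta Math. 148 (1982).

[GM] E. Gwynne and J. Miller, *Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$*, Invent. Math. 223 (2021).

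[K] G. Kozma, *The scaling limit of loop-erased random walk in three dimensions*, Acta Math. 199 (2007); arXiv:math/0508344.
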